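\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{The full and reduced $C^*$-algebras of Thompson's groups are MF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
A $C^*$-algebra or a group is MF if it can be approximated by matrices in the operator norm.
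We prove that the full and the reduced $C^*$-algebras of Thompson's groups $F$, $T$ and $V$ are MF.
In particular the three groups are MF, and none of them is stable in the operator norm.
The proof rests on what we call a regular deformation, a norm-continuous path along which
an infinite multiple of the regular representation acquires a trivial summand.
It applies to every hyperlinear group that acts properly on a CAT(0) cube complex,
of finite or infinite dimension.
\end{abstract}

\section{Introduction}

A separable $C^*$-algebra is \textit{MF} if it embeds in $\prod_n M_{d_n}/\bigoplus_n M_{d_n}$
for some sequence of complex matrix algebras $M_{d_n}$~\cite{BK}.
A countable group $G$ is \textit{MF} if it embeds in the unitary group of such a quotient~\cite{CDE};
this is the case as soon as the full algebra $C^*(G)$ or the reduced algebra $C^*_r(G)$ is MF.
\textit{Thompson's groups} $F\subset T\subset V$ are finitely presented groups of
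homeomorphisms of the Cantor set, of which $T$ and $V$ are simple~\cite{CFP}.
Our purpose is to prove that $C^*(G)$ and $C^*_r(G)$ are both MF for $G=F,T,V$
(Theorem~\ref{thm:main}).
This settles the question of whether Thompson's groups are MF;
see~\cite[Sect.~7]{FR} for a discussion of their approximation problems.

Haagerup and Thorbj{\o}rnsen~\cite{HT} proved that the reduced algebras of free groups are MF,
and Tikuisis, White and Winter~\cite{TWW} proved the same for amenable groups.
Later examples include the right-angled Artin groups, by Magee and Thomas~\cite{MT},
and many amalgams and graph products~\cite{GKMP}.
For full algebras the main examples have been the amenable groups and
the groups whose full algebra is residually finite-dimensional;
Shulman~\cite{Shu26} has recently added amalgams of amenable groups.
The arguments of~\cite{HT,MT} produce genuine finite-dimensional representations,
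whereas every such representation of $T$ or $V$ is trivial.
Chaudkhari, Juschenko and Muliarchyk~\cite{CJM} have shown that $V$ is sofic, and hence hyperlinear.
Their theorem is the closest earlier result, and it is an ingredient of our proof.

A hyperlinear approximation is allowed to fail completely on a subspace of small relative dimension,
and the difficulty is to repair it there.
For the full algebra there is a second difficulty:
one must approximate all unitary representations, including those that no trace detects.
We deal with both by means of regular deformations (see Definition~\ref{def:deformation}).
Such a deformation turns an arbitrary representation, stably, into a multiple of the regular one.
With its help we carry out the repair on an auxiliary infinite-dimensional space,
using only a compact perturbation of the regular representation.
The auxiliary space can then be placed inside the original matrices, away from the defective subspace.
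A proper action on a CAT(0) cube complex yields a regular deformation through a cocycle of
Guentner and Higson~\cite{GH}.
No bound on the dimension is needed, which matters because
Farley's complex for $V$~\cite{Far} is infinite-dimensional.

The idea of lifting through the trace-kernel ideal by $KK$-theory comes from
Schafhauser's proof~\cite{Sch} of the theorem of~\cite{TWW}.
That proof requires nuclearity, for which regular deformations are our substitute.
Our way of using homotopies goes back to Voiculescu~\cite{Voi91}.

Section 2 collects the facts that we need on MF algebras and on homotopies.
In Section 3 we define regular deformations and construct them from cube complexes.
Section 4 treats the reduced algebra, and Section 5 treats the full algebra
together with the completions in between.
In Section 6 we apply the results to Thompson's groups and to some other groups.

\section{MF algebras and homotopies}

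\begin{convention}
Groups are countable and discrete, Hilbert spaces are separable, ideals are closed,
and tensor products of $C^*$-algebras are minimal.
A homomorphism of $C^*$-algebras means a $*$-homomorphism, which need not be unital.
A \emph{homotopy} is a family $(\sigma_t)_{t\in[0,1]}$ of homomorphisms $A\to C$ such that
$t\mapsto\sigma_t(a)$ is continuous \emph{in norm} for each $a\in A$,
even when $C$ is a multiplier algebra.
We write $\bN=\{1,2,\dots\}$, and we denote by $\cL(H)$ and $\cK(H)$
the bounded and the compact operators on $H$.
\end{convention}

For a $C^*$-algebra $C$ we set
\[ C_\infty=\ell^\infty(\bN,C)/c_0(\bN,C),\qquad C_{\infty\infty}=(C_\infty)_\infty, \]
and we regard $C$ as the subalgebra of constant sequences.
The functor $C\mapsto C_\infty$ is exact.
Thus, if $q:C\to C/I$ is a quotient map, then $I_\infty$ is the kernel of the induced map $q_\infty$.

We call an arbitrary $C^*$-algebra $C$ \emph{MF} if all its separable $C^*$-subalgebras are MF.
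This is equivalent to the following local condition; cf.~\cite[Sect.~3]{BK}.
Given a finite tuple $x$ in $C$, finitely many $*$-polynomials $p_j$ without constant term,
and $\varepsilon>0$, there is a tuple $y$ in some $M_d$ such that
\begin{equation}\label{eq:local}
\bigl|\,\|p_j(y)\|-\|p_j(x)\|\,\bigr|<\varepsilon\quad\text{for all } j.
\end{equation}

\begin{lemma}\label{lem:permanence}
\begin{itemize}
\item[(1)] The MF property passes to subalgebras, to matrix amplifications,
and to closures of increasing unions.
\item[(2)] If $C_1,C_2,\dots$ are MF, then so are $\prod_nC_n$, $\prod_nC_n/\bigoplus_nC_n$,
and every norm ultraproduct of the $C_n$.
In particular, if $C$ is MF, then so are $C_\infty$ and $C_{\infty\infty}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part 1 is clear from the definition and from \eqref{eq:local}.
For Part 2, represent $x$ by tuples $x_n$ in $C_n$.
In each of the three cases we can choose, for every $j$, an index $n_j$ such that
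$\|p_j(x_{n_j})\|>\|p_j(x)\|-\varepsilon$ and $\|p_i(x_{n_j})\|<\|p_i(x)\|+\varepsilon$ for all $i$.
Approximate each $x_{n_j}$ by matrices and take the direct sum over $j$.
\end{proof}

The next proposition is known in various forms.
Part 1 is the device of~\cite{Voi91}.
Part 2 is a version of Shulman's homotopy lifting theorem~\cite{Shu25};
see also~\cite{ManT,CS}.
We include the short proof.

\begin{proposition}\label{prop:homotopy}
Let $A$ be a separable $C^*$-algebra, let $I$ be an ideal of a $C^*$-algebra $C$,
and let $q:C\to C/I$ be the quotient map.
\begin{itemize}
\item[(1)]
Let $\sigma_t:A\to C$ be a homotopy, and assume that $I$ is separable.
Then there is a homomorphism $\Theta:A\to C_\infty$ such that
\[ \Theta(a)-\sigma_0(a)\in I_\infty,\qquad \Theta(a)x=\sigma_1(a)x\qquad(a\in A,\ x\in I). \]
\item[(2)]
Let $\sigma_t:A\to C/I$ be a homotopy, and let $\varphi:A\to C$ be a homomorphism
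with $q\circ\varphi=\sigma_0$.
Then there is a homotopy $\varphi_s:A\to C_\infty$ such that
$\varphi_0=\varphi$ and $q_\infty\circ\varphi_s=\sigma_s$ for all $s$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $C'\subset C$ be a separable $C^*$-subalgebra, and set $I'=C'\cap I$.
An approximate unit of $I'$ which is quasicentral in $C'$ defines a positive contraction
$z\in I_\infty$ which commutes with $C'$ and satisfies $zx=x$ for $x\in I'$.
We obtain a homomorphism
\[ \mathrm{ev}_z:C([0,1],C')=C[0,1]\otimes C'\to C_\infty,\qquad f\otimes c\mapsto f(z)c, \]
which is the identity on constant functions.
For $Y\in C([0,1],C')$ we have
\begin{align}
&\mathrm{ev}_z(Y)-Y(0)\in I_\infty, \label{eq:ev1}\\
&\mathrm{ev}_z(Y)x=Y(1)x\quad\text{for } x\in I', \label{eq:ev2}\\
&\mathrm{ev}_z(Y)=Y(1)\quad\text{if $Y$ takes values in $I'$}, \label{eq:ev3}
\end{align}
as one checks on elementary tensors.
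\begin{itemize}
\item[(1)]
Take $C'$ to contain $I$ and all the $\sigma_t(A)$, and put
$\Theta(a)=\mathrm{ev}_z(t\mapsto\sigma_t(a))$.
The assertions are \eqref{eq:ev1} and \eqref{eq:ev2}.
\item[(2)]
Take $C'$ so that $\varphi(A)\subset C'$ and $\sigma_t(A)\subset q(C')$ for all $t$.
For $a\in A$, choose a lift $Y_a\in C([0,1],C')$ of $t\mapsto\sigma_t(a)$ with $Y_a(0)=\varphi(a)$,
and put
\[ \varphi_s(a)=\mathrm{ev}_z\bigl(t\mapsto Y_a(s(1-t))\bigr). \]
Two choices of $Y_a$ differ by an $I'$-valued function vanishing at $0$.
By \eqref{eq:ev3} they give the same $\varphi_s(a)$.
Linear combinations, products and adjoints of admissible lifts are admissible,
so $\varphi_s$ is a homomorphism.
It is continuous in $s$ because $Y_a$ is uniformly continuous.
Clearly $\varphi_0=\varphi$, and \eqref{eq:ev1} gives $q_\infty(\varphi_s(a))=\sigma_s(a)$.
\qedhere
\end{itemize}
\end{proof}

\section{Regular deformations}

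Let $G$ be a group with identity element $e$.
We denote by $1_G$ the trivial representation, by $\lambda$ the left regular representation,
and by $\pi^\infty$ the direct sum of countably many copies of a representation $\pi$.
The canonical unitaries of $C^*_r(G)$ are written $\lambda_g$.

\begin{definition}\label{def:deformation}
A \emph{regular deformation} of $G$ is a family $(\rho_t)_{t\in[0,1]}$ of unitary representations
on one Hilbert space such that $t\mapsto\rho_t(g)$ is norm-continuous for each $g\in G$, and
\[ \rho_0\cong\lambda^\infty,\qquad \rho_1\cong 1_G\oplus\lambda^\infty. \]
\end{definition}

An action of $G$ by automorphisms on a CAT(0) cube complex is said to be \emph{proper}
if, for a vertex $o$, the sets $\{g\in G\mid d(o,go)\le r\}$ are all finite.
The complex need not be finite-dimensional, and the action need not be cocompact.

\begin{proposition}\label{prop:cube}
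A group which acts properly on a CAT(0) cube complex admits a regular deformation.
\end{proposition}

\begin{proof}
We use the cocycle of Guentner and Higson~\cite{GH},
which extends constructions for trees in~\cite{JV,PS}.
We recall it in full to make clear that the dimension plays no role.
Replacing the complex by the convex hull of an orbit,
we may assume that its vertex set $X$ is countable.
Let $\alpha$ be the permutation representation on $\ell^2(X)$.

Let $\mathfrak{h}$ be a half-space.
The edges dual to its boundary hyperplane are pairwise disjoint.
Define a unitary $R_t(\mathfrak{h})$ on $\ell^2(X)$ as follows.
For each such edge $\{v,v'\}$ with $v\notin\mathfrak{h}$ and $v'\in\mathfrak{h}$, it acts by
\[ \delta_v\mapsto\cos\tfrac{\pi t}{2}\,\delta_v+\sin\tfrac{\pi t}{2}\,\delta_{v'},\qquad
\delta_{v'}\mapsto-\sin\tfrac{\pi t}{2}\,\delta_v+\cos\tfrac{\pi t}{2}\,\delta_{v'}, \]
and it fixes the remaining basis vectors.
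This is norm-continuous in $t$, and the complementary half-space gives the inverse unitary.

Suppose that the boundary hyperplanes of $\mathfrak{h}$ and $\mathfrak{k}$ cross.
We claim that $R_t(\mathfrak{h})$ and $R_t(\mathfrak{k})$ commute.
If two edges at a vertex are dual to these two hyperplanes, then they span a square,
since hyperplanes of a CAT(0) cube complex do not inter-osculate~\cite{HW}.
Hence each component of the graph formed by $X$ and the edges dual to the two hyperplanes
is a vertex, an edge, or the boundary of a square.
On a component of the first two kinds, one of the two unitaries is the identity.
On a square they have the form $R\otimes1$ and $1\otimes R$ on $\bC^2\otimes\bC^2$.
This proves the claim.

For an edge path $y=v_0,v_1,\dots,v_n=x$, let $\mathfrak{h}_i$ be the half-space
which contains $v_i$ but not $v_{i-1}$, and set
\[ c_t(x,y)=R_t(\mathfrak{h}_n)\cdots R_t(\mathfrak{h}_1). \]
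Two edge paths with the same ends are related by backtracks and by moves across squares.
Therefore $c_t(x,y)$ depends only on $x$ and $y$, and we have
\[ c_t(x,y)c_t(y,z)=c_t(x,z),\qquad \alpha(g)c_t(x,y)\alpha(g)^{-1}=c_t(gx,gy). \]
It follows that $\alpha_t(g)=c_t(o,go)\alpha(g)$ defines a unitary representation,
norm-continuous in $t$ for each $g$.
We have $\alpha_0=\alpha$.
Since $c_1(x,y)\delta_y=\delta_x$, the representation $\alpha_1$ fixes $\delta_o$.

The vertex stabilizers are finite, so $\alpha$ is contained in $\lambda^\infty$.
Put $\beta_t=(\alpha_t\oplus\lambda)^\infty$.
Then $\beta_0\cong\lambda^\infty$, and $\beta_1\cong1_G\oplus\beta_1$
because $\beta_1$ contains $1_G$ infinitely often.
Follow the path $\beta_t$, and then the path $1_G\oplus\beta_{1-t}$ transported by this last equivalence.
The result is a regular deformation.
\end{proof}

\begin{remark}
An infinite group with property (T) has no regular deformation.
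Indeed, the Kazhdan projection would give a norm-continuous path of projections
from zero to a non-zero projection.
\end{remark}

For a unital $C^*$-algebra $C$ and a Hilbert space $H$, we write $\cK_C(H)=C\otimes\cK(H)$,
and we let $\cL_C(H)$ be its multiplier algebra.
This is the algebra of adjointable operators on the Hilbert $C$-module $C\otimes H$,
and it contains $\cL(H)$.
We define a non-unital representation of $C^*_r(G)$ by
\[ \Lambda=\lambda^\infty\oplus0\quad\text{on}\quad H_\Lambda=\ell^2(G\times\bN)\oplus\ell^2(\bN). \]
A \emph{scalar copy} of $\Lambda$ is a homomorphism $C^*_r(G)\to\cL(H)\subset\cL_C(H)$
obtained from $\Lambda$ by a unitary $H_\Lambda\to H$ of Hilbert spaces.

\begin{proposition}\label{prop:trivialize}
Assume that $G$ admits a regular deformation.
For every unital $C^*$-algebra $C$ and every homomorphism $\sigma:C^*_r(G)\to\cL_C(H)$,
the homomorphism $\sigma\oplus\Lambda$ is homotopic to a scalar copy of $\Lambda$.
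\end{proposition}

\begin{proof}
Let $(\rho_t)$ be a regular deformation on $H_\rho$.
By Fell's absorption principle, $\lambda_g\mapsto\lambda_g\otimes\rho_t(g)$ extends to a homomorphism
$C^*_r(G)\to C^*_r(G)\otimes\cL(H_\rho)$.
Hence
\[ \sigma_t(\lambda_g)=\sigma(\lambda_g)\otimes\rho_t(g) \]
defines homomorphisms $\sigma_t:C^*_r(G)\to\cL_C(H\otimes H_\rho)$.
They are contractive and depend continuously on $t$ on the generators, so they form a homotopy.

Write $C\otimes H=\mathcal{E}\oplus\mathcal{E}'$, where $\mathcal{E}$ is the range of $\sigma(1)$.
Then $\sigma_0$ is zero on $\mathcal{E}'\otimes H_\rho$.
On $\mathcal{E}\otimes H_\rho$ it is unitarily equivalent to $1\otimes\lambda^\infty$,
by means of the unitary $\xi\otimes\delta_g\mapsto\sigma(\lambda_g)\xi\otimes\delta_g$
of $\mathcal{E}\otimes\ell^2(G)$.
By Kasparov's stabilization theorem~\cite[Chap.~6]{Lan}, both
$(\mathcal{E}\oplus C)\otimes\ell^2(\bN)$ and $(\mathcal{E}'\oplus C)\otimes\ell^2(\bN)$
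are isomorphic to $C\otimes\ell^2(\bN)$.
Thus, as representations on Hilbert $C$-modules,
\[ \sigma_0\oplus\Lambda\cong\Lambda,\qquad
\sigma_1\oplus\Lambda\cong\sigma\oplus\sigma_0\oplus\Lambda\cong\sigma\oplus\Lambda. \]
Consequently $\sigma\oplus\Lambda$ is homotopic to $W\Lambda'(\cdot)W^*$,
where $\Lambda'$ is a scalar copy of $\Lambda$ and $W$ is a unitary in $\cL_C(H\oplus H_\Lambda)$.
The unitary group of this algebra is path-connected in norm~\cite{Min}, and the result follows.
\end{proof}

\section{The reduced $C^*$-algebra}

Recall that $G$ is \emph{hyperlinear} if there are maps $u_n:G\to U(d_n)$,
with $d_n\to\infty$ and $u_n(e)=1$, such that
\begin{equation}\label{eq:hyperlinear}
\|u_n(g)u_n(g')-u_n(gg')\|_2\to0,\qquad \tr u_n(g)\to\delta_{g,e}\qquad(g,g'\in G).
\end{equation}
Here $\tr$ is the normalized trace, and $\|x\|_2=\tr(x^*x)^{1/2}$.
A separable $C^*$-algebra \emph{satisfies the UCT} if it is $KK$-equivalent
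to a separable commutative $C^*$-algebra.
This section is devoted to the following theorem; its proof comes after some preparation.

\begin{theorem}\label{thm:reduced}
Let $G$ be a hyperlinear group which admits a regular deformation.
If $C^*_r(G)$ satisfies the UCT, then $C^*_r(G)$ is MF.
\end{theorem}

Let $A$ be separable and $C$ unital.
A \emph{Cuntz pair} is a pair of homomorphisms $\varphi^\pm:A\to\cL_C(H)$
such that $\varphi^+(a)-\varphi^-(a)\in\cK_C(H)$ for all $a$.
Every element of $KK(A,C)$ is the class $[\varphi^+,\varphi^-]$ of a Cuntz pair
with $H$ infinite-dimensional.
We will use two known theorems: see~\cite{RS} for (1), and \cite[Theorem~3.8]{DE} or~\cite{GS} for (2).

\begin{theorem}\label{thm:KK}
Let $A$ be a separable $C^*$-algebra, and let $C$ be a unital one.
\begin{itemize}
\item[(1)] (Rosenberg--Schochet)
If $A$ satisfies the UCT and $K_*(C)$ is divisible, then the natural map
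$KK(A,C)\to\bigoplus_{i=0,1}\operatorname{Hom}(K_i(A),K_i(C))$ is an isomorphism.
\item[(2)] (Dadarlat--Eilers)
If a Cuntz pair on $H$ satisfies $[\varphi^+,\varphi^-]=0$, then there are a homomorphism
$\sigma:A\to\cL_C(H')$ and unitaries $v_n\in1+\cK_C(H\oplus H')$ such that
\[ \|v_n(\varphi^+(a)\oplus\sigma(a))v_n^*-\varphi^-(a)\oplus\sigma(a)\|\to0\qquad(a\in A). \]
\end{itemize}
\end{theorem}

Until the end of this section, $G$ is as in Theorem~\ref{thm:reduced}, and $A=C^*_r(G)$.
Fix maps $u_n$ as in \eqref{eq:hyperlinear} and a free ultrafilter $\omega$ on $\bN$.
Let $Q$ be the norm ultraproduct of the $M_{d_n}$, and set
\[ J=\{(x_n)\in Q\mid\lim_\omega\|x_n\|_2=0\},\qquad N=Q/J. \]
Then $N$ is a von Neumann algebra with a faithful trace.
Let $\cU$ be the universal UHF algebra, and set
\[ B=Q\otimes\cU,\qquad I=J\otimes\cU,\qquad \overline{B}=N\otimes\cU=B/I. \]
We regard $Q$ as a subalgebra of $B$, and we write $q:B\to\overline{B}$ for the quotient map.
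The same letter denotes the induced map $\cL_B(H)\to\cL_{\overline{B}}(H)$.
This map is surjective by the noncommutative Tietze theorem~\cite[Chap.~6]{Lan},
and its restriction to $\cK_B(H)$ has kernel $I\otimes\cK(H)$.

Let $u_g=(u_n(g))\in Q$.
By \eqref{eq:hyperlinear}, $g\mapsto q(u_g)$ is a unitary representation in $N$
with trace $\delta_{g,e}$.
Since the trace of $N$ is faithful, it extends to an injective homomorphism
\[ \theta:A\to\overline{B},\qquad\theta(\lambda_g)=q(u_g). \]

We first find room in $Q$ for many copies of the regular representation.

\begin{lemma}\label{lem:room}
For every separable $C^*$-subalgebra $I_0\subset I$ there are a projection $h\in J$
and elements $x_1,x_2,\ldots\in J$ such that $hc=ch=c$ for all $c\in I_0$, and
\begin{equation}\label{eq:room}
hx_k=0,\qquad x_k^*u_gx_l=\delta_{g,e}\,\delta_{k,l}\,h\qquad(g\in G,\ k,l\in\bN).
\end{equation}
\end{lemma}

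\begin{proof}
We have $I_0\subset J_0\otimes\cU$ for a separable $C^*$-subalgebra $J_0\subset J$.
Represent a strictly positive element of $J_0$ by positive matrices $b_n$,
and let $h_n$ be the spectral projection of $b_n$ for the interval $((\tr b_n)^{1/2},\infty)$.
Both $\tr h_n$ and $\|(1-h_n)b_n\|$ are at most $(\tr b_n)^{1/2}$.
Hence $h=(h_n)$ lies in $J$ and is a unit for $I_0$.
Let $r_n$ be the rank of $h_n$, so that $\lim_\omega r_n/d_n=0$.

The system \eqref{eq:room} consists of countably many equations in the unit ball of $Q$.
By the usual diagonal argument (countable saturation of $Q$), it is enough to solve it
for $k,l\le m$ and $g\in S\cup\{e\}$, where $m\in\bN$ and $S\subset G\setminus\{e\}$ is finite.
Put $c_n=(1+m(2|S|+1))r_n$.
Since $\lim_\omega c_n/d_n=0$, we need only consider those $n$ for which $c_n\le d_n/2$.

We choose unit vectors $\xi_1,\dots,\xi_{mr_n}\in\bC^{d_n}$ one after another.
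At each step, let $L$ be the orthogonal complement of the range of $h_n$ and of all the vectors
$\xi_i$, $u_n(g)\xi_i$, $u_n(g)^*\xi_i$ with $g\in S$ and $\xi_i$ already chosen.
Its codimension is at most $c_n$, so $\ell=\dim L\ge d_n/2$.
The compression $y_g$ of $u_n(g)$ to $L$ is a contraction whose unnormalized trace satisfies
$|\Tr y_g|\le|\Tr u_n(g)|+c_n$.
The mean of $|\langle y_g\xi,\xi\rangle|^2$ over the unit sphere of $L$ equals
\[ \frac{|\Tr y_g|^2+\Tr y_g^*y_g}{\ell(\ell+1)}. \]
Therefore we can take as the next vector a unit vector $\xi\in L$ with
\[ \sum_{g\in S}|\langle u_n(g)\xi,\xi\rangle|^2\le\varepsilon_n^2,\qquad\text{where}\quad
\varepsilon_n^2=\sum_{g\in S}\Bigl(4\bigl(|\tr u_n(g)|+\tfrac{c_n}{d_n}\bigr)^2+\tfrac{2}{d_n}\Bigr). \]
Note that $\lim_\omega\varepsilon_n=0$.
The $\xi_i$ are orthonormal.
For $g\in S$, the matrix $(\langle u_n(g)\xi_i,\xi_j\rangle)$ is diagonal
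and has norm at most $\varepsilon_n$.
Divide the $\xi_i$ into $m$ groups of size $r_n$, and let $x_{k,n}$ be a partial isometry
from the range of $h_n$ onto the span of the $k$-th group.
Then the $x_k=(x_{k,n})$ solve the finite system.

Finally, every solution of \eqref{eq:room} lies in $J$, since $x_k^*x_k=h$.
\end{proof}

Let $E\subset B$ be a separable $C^*$-subalgebra which contains all the $u_g$
and satisfies $q(E)=\theta(A)$.
Put $I_0=E\cap I$ and $\kappa=\theta^{-1}\circ q:E\to A$.
For $b\in E$, let
\[ \Delta(b)=b\oplus\Lambda(\kappa(b))\in\cL_B(\bC\oplus H_\Lambda). \]
Multiplication by these operators preserves $I_0\otimes\cK(\bC\oplus H_\Lambda)$, so
\[ D(E)=\Delta(E)+I_0\otimes\cK(\bC\oplus H_\Lambda) \]
is a $C^*$-subalgebra of $\cL_B(\bC\oplus H_\Lambda)$.

\begin{proposition}\label{prop:D}
The algebra $D(E)$ is MF.
\end{proposition}

\begin{proof}
We embed $D(E)$ in $B\otimes\cK(\ell^2(\{0\}\cup\bN))$.
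The latter is the closure of an increasing union of matrix algebras over $Q$,
and so it is MF by Lemma~\ref{lem:permanence}.

The standard basis of $\bC\oplus H_\Lambda$ is indexed by $\{0\}\sqcup(G\times\bN)\sqcup\bN$.
We write $e_{\mu\nu}$ for matrix units, and we identify $b\in B$ with $b\otimes e_{00}$.
Take $h$ and $x_k$ for $I_0$ as in Lemma~\ref{lem:room}.
Then $I_0x_k=I_0hx_k=0$.
Since $I_0$ is an ideal of $E$ which contains $u_fu_g-u_{fg}$ and $u_f^*u_g-u_{f^{-1}g}$, we have
\begin{equation}\label{eq:exact}
I_0u_gx_k=0,\qquad u_fu_gx_k=u_{fg}x_k,\qquad u_f^*u_gx_k=u_{f^{-1}g}x_k\qquad(f,g\in G).
\end{equation}
Define
\[ y_i=1\otimes e_{i0}\quad(i\in\{0\}\cup\bN),\qquad
y_{(g,k)}=u_gx_k\otimes e_{00}\quad((g,k)\in G\times\bN). \]
By \eqref{eq:room} and \eqref{eq:exact}, we have $c\,y_\mu^*y_\nu\,c'=\delta_{\mu,\nu}\,cc'$
for all $c,c'\in I_0$.
Hence the formula
\[ \iota_0(c\otimes e_{\mu\nu})=y_\mu\,c\,y_\nu^* \]
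defines a homomorphism from $I_0\otimes\cK(\bC\oplus H_\Lambda)$ to $I\otimes\cK(\ell^2(\{0\}\cup\bN))$.
It is the identity on the full corner $I_0\otimes e_{00}$, and so it is injective.

We claim that
\begin{equation}\label{eq:equivariant}
b\,\iota_0(z)=\iota_0(\Delta(b)z)\qquad(b\in E,\ z\in I_0\otimes\cK(\bC\oplus H_\Lambda)).
\end{equation}
The $u_f$ and $I_0$ span a dense subspace of $E$.
We may thus assume that $b=u_f$ or $b\in I_0$, and that $z=c\otimes e_{\mu\nu}$.
If $\mu=0$, both sides equal $bc\,y_\nu^*$.
If $\mu\in\bN$, both sides vanish.
If $\mu=(g,k)$, then by \eqref{eq:exact} both sides equal $y_{(fg,k)}\,c\,y_\nu^*$ when $b=u_f$,
and both vanish when $b\in I_0$.
This proves \eqref{eq:equivariant}.

Now put $\iota(\Delta(b)+z)=b+\iota_0(z)$.
This is well defined.
Indeed, if $\Delta(b)$ lies in $I_0\otimes\cK(\bC\oplus H_\Lambda)$,
then $b\in I_0$ and $\iota_0(\Delta(b))=b$.
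By \eqref{eq:equivariant} and its adjoint, $\iota$ is a homomorphism.
If $b+\iota_0(z)=0$, then $q(b)=0$.
In that case $\Delta(b)+z$ lies in the domain of $\iota_0$, and so it is zero.
Thus $\iota$ is injective.
\end{proof}

\begin{lemma}\label{lem:KK-lift}
There is a Cuntz pair $\varphi^\pm:A\to\cL_B(H)$ such that
$[q\varphi^+,q\varphi^-]=[\theta]$ in $KK(A,\overline{B})$.
Moreover, $K_1(\overline{B})=0$.
\end{lemma}

\begin{proof}
We have $K_*(B)=K_*(Q)\otimes\mathbb{Q}$ and $K_*(\overline{B})=K_*(N)\otimes\mathbb{Q}$.
Since $N$ is a von Neumann algebra, $K_1(N)=0$.
Every projection in $M_k(N)$ is represented by a sequence of projections,
so $K_0(Q)\to K_0(N)$ is surjective.
Therefore $K_*(B)\to K_*(\overline{B})$ is a surjection of rational vector spaces, and it has a section.
By Theorem~\ref{thm:KK} (1), the map $KK(A,B)\to KK(A,\overline{B})$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
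We will embed $A$ in $D(E)_{\infty\infty}$ for a suitable $E$.
By Proposition~\ref{prop:D} and Lemma~\ref{lem:permanence}, this is enough.
For $a\in A$, let $\tilde{a}\in B$ denote any lift of $\theta(a)$.

\emph{Step 1: a lift of $\theta$ up to an extra summand.}
Take $\varphi^\pm$ as in Lemma~\ref{lem:KK-lift}.
The Cuntz pair $(0\oplus q\varphi^+,\theta\oplus q\varphi^-)$ on $\bC\oplus H$ has class zero.
By Theorem~\ref{thm:KK} (2), there are $\sigma:A\to\cL_{\overline{B}}(H')$
and unitaries $v_n\in1+\cK_{\overline{B}}(\bC\oplus H\oplus H')$ such that
\begin{equation}\label{eq:DE}
v_n\bigl(0\oplus q\varphi^+(a)\oplus\sigma(a)\bigr)v_n^*\longrightarrow
\theta(a)\oplus q\varphi^-(a)\oplus\sigma(a)\qquad(a\in A).
\end{equation}
Replace $\sigma$ by $\sigma\oplus\Lambda$, and $v_n$ by $v_n\oplus1$.
By Proposition~\ref{prop:trivialize}, $\sigma$ is now homotopic to a scalar copy $\Lambda'$ of $\Lambda$.
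Being scalar, $\Lambda'$ lifts to $\cL_B(H')$.
Proposition~\ref{prop:homotopy} (2) then gives a homomorphism
\[ \tilde\sigma:A\to\cL_B(H')_\infty \]
which is homotopic to $\Lambda'$ and satisfies $q_\infty\circ\tilde\sigma=\sigma$.

Since $K_1(\overline{B})=0$, each $v_n$ is connected to $1$ through unitaries of the same form.
Hence it lifts to a unitary $w_n\in1+\cK_B(\bC\oplus H\oplus H')$.
Set
\[ H''=H\oplus H'\oplus H_\Lambda,\qquad
\mathcal{C}=\cL_B(\bC\oplus H''),\qquad \mathcal{I}=I\otimes\cK(\bC\oplus H''), \]
and let $w=(w_n\oplus1)\in\mathcal{C}_\infty$.
Define homomorphisms $\Phi:A\to\mathcal{C}_\infty$ and $\eta:A\to\cL_B(H'')_\infty$ by
\[ \Phi(a)=w\bigl(0\oplus\varphi^+(a)\oplus\tilde\sigma(a)\oplus\Lambda(a)\bigr)w^*,\qquad
\eta=\varphi^-\oplus\tilde\sigma\oplus\Lambda. \]
The difference $\Phi(a)-\tilde{a}\oplus\eta(a)$ lies in $\cK_B(\bC\oplus H'')_\infty$,
because $w-1$, $\varphi^+(a)-\varphi^-(a)$ and $\tilde{a}\oplus0$ do.
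By \eqref{eq:DE}, it is annihilated by $q_\infty$.
Therefore
\begin{equation}\label{eq:Phi}
\Phi(a)-\tilde{a}\oplus\eta(a)\in\mathcal{I}_\infty\qquad(a\in A).
\end{equation}

\emph{Step 2: making the extra summand regular.}
The homomorphism $\eta$ is homotopic to $\varphi^-\oplus\Lambda'\oplus\Lambda$.
By Proposition~\ref{prop:trivialize}, this is in turn homotopic to a scalar copy of $\Lambda$.
After identifying $H''$ with $H_\Lambda$, we obtain a homotopy
$\eta_t:A\to\cL_B(H'')_\infty$ with $\eta_0=\eta$ and $\eta_1=\Lambda$.
The maps
\[ A\to\mathcal{C}_\infty/\mathcal{I}_\infty,\qquad
a\mapsto\tilde{a}\oplus\eta_t(a)+\mathcal{I}_\infty, \]
do not depend on the choice of the lifts $\tilde{a}$, and they form a homotopy of homomorphisms.
By \eqref{eq:Phi}, the initial one lifts to $\Phi$.
Apply Proposition~\ref{prop:homotopy} (2) to the ideal $\mathcal{I}_\infty$ of $\mathcal{C}_\infty$.
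It yields a homomorphism $\Psi:A\to\mathcal{C}_{\infty\infty}$ such that
\begin{equation}\label{eq:Psi}
\Psi(a)-\tilde{a}\oplus\Lambda(a)\in\mathcal{I}_{\infty\infty}\qquad(a\in A).
\end{equation}
If $\Psi(a)=0$, then the constant element $\tilde{a}\oplus\Lambda(a)$ lies in $\mathcal{I}$,
so that $\theta(a)=0$ and $a=0$.
Thus $\Psi$ is injective.

\emph{Step 3: the choice of $E$.}
For each $g\in G$, represent $\Psi(\lambda_g)-u_g\oplus\Lambda(\lambda_g)$
by a bounded double sequence in $\mathcal{I}$; this is possible by \eqref{eq:Psi}.
Altogether these involve countably many elements.
Hence they all lie in $I_1\otimes\cK(\bC\oplus H_\Lambda)$
for some separable $C^*$-subalgebra $I_1\subset I$.
Let $E$ be generated by $I_1$ and the $u_g$.
Then $q(E)=\theta(A)$, and $\Psi(\lambda_g)\in D(E)_{\infty\infty}$ for every $g$.
It follows that $\Psi$ embeds $A$ in $D(E)_{\infty\infty}$.
\end{proof}

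\section{The full $C^*$-algebra and intermediate completions}

\begin{definition}\label{def:ideal}
An \emph{ideal completion} of $G$ is the $C^*$-algebra $C^*_\pi(G)$ generated by a non-zero
unitary representation $\pi$ such that $\pi\otimes\rho$ is weakly contained in $\pi$
for every unitary representation $\rho$.
\end{definition}

The algebra $C^*(G)$ is an ideal completion, and so is $C^*_r(G)$ by Fell's absorption principle.
Further examples are the $\ell^p$-completions of Brown and Guentner~\cite{BG}.
Taking $\rho=\lambda$, we see that every ideal completion maps onto $C^*_r(G)$.

\begin{theorem}\label{thm:full}
Let $G$ be a group which admits a regular deformation.
\begin{itemize}
\item[(1)] If $C^*_r(G)$ is MF, then every ideal completion of $G$ is MF.
\item[(2)] If $G$ is an MF group, then $C^*(G)$ is MF.
\end{itemize}
\end{theorem}

The proof uses the following consequence of Voiculescu's absorption theorem.

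\begin{lemma}\label{lem:split}
Let $A_0$ be a separable unital MF algebra, and let $\sigma:A_0\to\cL(H)$ be a unital representation.
Then the $C^*$-algebra
\[ P=\{(a,x)\in A_0\oplus\cL(H)\mid x-\sigma(a)\in\cK(H)\} \]
is MF.
\end{lemma}

\begin{proof}
Embed $A_0$ in $\prod_mM_{d_m}/\bigoplus_mM_{d_m}$.
Cutting down by projections which lift the image of $1$, we may assume that the embedding is unital.
Choose a representing sequence $(\psi_m(a))$ for each $a\in A_0$, and put
\[ H_n=\bigoplus_{m\ge n}\bC^{d_m},\qquad Z_n(a)=\bigoplus_{m\ge n}\psi_m(a),\qquad
E_n=Z_n(A_0)+\cK(H_n). \]
The essential norm of a block diagonal operator is the upper limit of the norms of its blocks.
Hence $E_n$ is a unital $C^*$-algebra, and we have an extension
\begin{equation}\label{eq:extension}
0\longrightarrow\cK(H_n)\longrightarrow E_n\overset{\kappa_n}{\longrightarrow}A_0\longrightarrow0,
\qquad\kappa_n(Z_n(a))=a.
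\end{equation}
The compressions of $E_n$ to the first $k$ blocks are asymptotically multiplicative
and asymptotically isometric as $k\to\infty$.
So $E_n$ is MF.

The unital representation $\sigma\circ\kappa_n$ of $E_n$ vanishes on the compact operators.
By Voiculescu's theorem~\cite{Voi76}, there is a unitary $W_n:H_n\to H_n\oplus H$ such that
$W_nyW_n^*-y\oplus\sigma(\kappa_n(y))$ is compact for every $y\in E_n$.
Therefore the MF algebra $D_n=W_nE_nW_n^*$ contains $Z_n(a)\oplus x$ for all $(a,x)\in P$.
As $n\to\infty$, the maps $Z_n$ are asymptotically linear, $*$-preserving, multiplicative and isometric.
Thus $(a,x)\mapsto(Z_n(a)\oplus x)_n$ embeds $P$ in $\prod_nD_n/\bigoplus_nD_n$,
which is MF by Lemma~\ref{lem:permanence}.
\end{proof}

An \emph{asymptotic representation} of $G$ is a sequence of maps $\varphi_n:G\to U(d_n)$ such that
$\|\varphi_n(g)\varphi_n(g')-\varphi_n(gg')\|\to0$ in the operator norm for all $g,g'\in G$.
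We extend each $\varphi_n$ linearly to the group algebra $\bC G$.
The group $G$ is MF precisely when it has an asymptotic representation with
$\limsup_n\|\varphi_n(g)-1\|>0$ for all $g\neq e$.

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Let $A=C^*_\pi(G)$ be an ideal completion.
We first show that $A$ is MF whenever the canonical map $A\to C^*_r(G)$
factors through an MF quotient $A_0$ of $A$.
Write $\bar{a}$ for the image of $a\in A$ in $A_0$.

Let $(\rho_t)$ be a regular deformation.
By Definition~\ref{def:ideal}, the representations $\pi\otimes\rho_t$ extend to a homotopy
$\sigma_t:A\to\cL(H)$.
The representation $\sigma_1$ contains $\pi$, and so it is faithful.
By Fell's absorption principle $\sigma_0$ is a multiple of $\lambda$,
so that $\sigma_0(a)=\sigma(\bar{a})$ for a unital representation $\sigma$ of $A_0$.
Apply Proposition~\ref{prop:homotopy} (1) to the ideal $\cK(H)$ of $\cL(H)$.
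We obtain $\Theta:A\to\cL(H)_\infty$ such that
\[ \Theta(a)-\sigma(\bar{a})\in\cK(H)_\infty,\qquad\Theta(a)x=\sigma_1(a)x\quad(x\in\cK(H)). \]
The second relation shows that $\Theta$ is injective.
The first shows that $a\mapsto(\bar{a},\Theta(a))$ takes values in $P_\infty$,
where $P$ is the algebra of Lemma~\ref{lem:split}.
Hence $A$ is MF.
\begin{itemize}
\item[(1)]
Take $A_0=C^*_r(G)$.
\item[(2)]
Each asymptotic representation defines a $C^*$-seminorm $z\mapsto\limsup_n\|\varphi_n(z)\|$ on $\bC G$.
Let $A_0$ be the quotient of $C^*(G)$ given by the supremum of these seminorms.
By separability, countably many of them have the same supremum.
So $A_0$ is MF by Lemma~\ref{lem:permanence}.

Consider all functions on $G$ of the form $\psi(g)=\lim_n\langle\varphi_n(g)\xi_n,\xi_n\rangle$,
where $(\varphi_n)$ is an asymptotic representation and the $\xi_n$ are unit vectors.
They define states on $A_0$.
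They include the constant function $1$, and by direct sums and tensor products
they are closed under convex combinations and under products.
Let $g\neq e$.
Since $G$ is MF, passing to a subsequence gives such a $\psi$ with $\psi(g)\neq1$,
and then $|(1+\psi(g))/2|<1$.
Products of high powers of the functions $(1+\psi)/2$ converge pointwise to $g\mapsto\delta_{g,e}$.
Hence the canonical trace is a state on $A_0$, and so $\lambda$ factors through $A_0$.
We may now apply the first part of the proof with $A=C^*(G)$.
\qedhere
\end{itemize}
\end{proof}

\begin{corollary}\label{cor:cube}
Let $G$ be a hyperlinear group which acts properly on a CAT(0) cube complex.
Then every ideal completion of $G$ is MF.
In particular, $C^*(G)$ and $C^*_r(G)$ are MF.
\end{corollary}

\begin{proof}
The combinatorial distance on the vertices is conditionally of negative type~\cite{NR97},
so $G$ has the Haagerup property.
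The reduced algebra of a group with the Haagerup property satisfies the UCT,
by Tu~\cite[Proposition~10.7]{Tu}, who builds on Higson and Kasparov~\cite{HK}.
Now combine Proposition~\ref{prop:cube}, Theorem~\ref{thm:reduced} and Theorem~\ref{thm:full} (1).
\end{proof}

\section{Thompson's groups and further examples}

The group $V$ consists of those homeomorphisms of $\{0,1\}^{\bN}$
which are given by finitely many replacements of prefixes.
The subgroups $F$ and $T$ consist of the elements which preserve
the lexicographic order and the associated cyclic order, respectively.
We need the following facts: see~\cite{CFP} for (1), \cite{Far} for (2),
and \cite[Theorem~1.1]{CJM} for (3).

\begin{theorem}\label{thm:Thompson}
\begin{itemize}
\item[(1)] (Thompson)
The groups $F$, $T$ and $V$ are finitely presented.
The groups $[F,F]$, $T$ and $V$ are infinite and simple.
\item[(2)] (Farley)
The group $V$ acts properly on a CAT(0) cube complex.
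\item[(3)] (Chaudkhari--Juschenko--Muliarchyk)
The group $V$ is sofic, and hence hyperlinear.
\end{itemize}
\end{theorem}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $G$ be $F$, $T$, $V$, or any other subgroup of $V$.
\begin{itemize}
\item[(1)]
The algebras $C^*(G)$ and $C^*_r(G)$, and all other ideal completions of $G$, are MF.
\item[(2)]
There is an asymptotic representation $(\varphi_n)$ of $G$ such that
\[ \lim_{n\to\infty}\|\varphi_n(z)\|=\|\lambda(z)\|\qquad(z\in\bC G). \]
In particular, $G$ is an MF group.
\end{itemize}
\end{theorem}

\begin{proof}
The properties in Theorem~\ref{thm:Thompson} (2) and (3) pass to subgroups.
So Part 1 follows from Corollary~\ref{cor:cube}.

For Part 2, embed $C^*_r(G)$ unitally in $\prod_nM_{d_n}/\bigoplus_nM_{d_n}$,
and lift each $\lambda_g$ to a sequence of unitaries $\psi_n(g)$.
Then $(\psi_n)$ is an asymptotic representation with $\limsup_n\|\psi_n(z)\|=\|\lambda(z)\|$.
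Put $\varphi_n=\psi_n\oplus\psi_{n+1}\oplus\dots\oplus\psi_{m(n)}$.
If $m(n)$ grows fast enough, the upper limit becomes a limit for all $z$ in a countable
$\ell^1$-dense subset of $\bC G$, and hence for all $z$.
\end{proof}

Thus $T$ and $V$ are finitely presented infinite simple groups which are MF.

A group is \emph{stable in the operator norm}, or \emph{matricially stable}~\cite{ESS},
if for every asymptotic representation $(\varphi_n)$ there are homomorphisms $\pi_n:G\to U(d_n)$
such that $\|\varphi_n(g)-\pi_n(g)\|\to0$ for each $g\in G$.

\begin{corollary}
Let $G$ be $F$, $T$ or $V$.
\begin{itemize}
\item[(1)] $G$ is not stable in the operator norm.
\item[(2)] $C^*(G)$ is stably finite.
\item[(3)] The Brown--Douglas--Fillmore semigroup $\operatorname{Ext}(C^*_r(G))$ is not a group.
\end{itemize}
\end{corollary}

\begin{proof}
\begin{itemize}
\item[(1)]
If $G$ were stable, then by Theorem~\ref{thm:main} (2)
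its finite-dimensional representations would separate points.
By Malcev's theorem $G$ would be residually finite, contrary to Theorem~\ref{thm:Thompson} (1).
\item[(2)]
Every MF algebra is stably finite.
\item[(3)]
We follow the argument of Voiculescu which is used in~\cite{HT}.
Consider the extension \eqref{eq:extension} for $A_0=C^*_r(G)$.
If it were invertible, it would have a unital completely positive splitting.
Compressing this splitting to the blocks would show that $C^*_r(G)$ is quasidiagonal,
and then $G$ would be amenable by Rosenberg's theorem; see~\cite[Chap.~7]{BO}.
But $T$ and $V$ contain non-abelian free groups, and $F$ is non-amenable by~\cite{OAI}.
\qedhere
\end{itemize}
\end{proof}

\begin{example}
Finitely generated Coxeter groups~\cite{NR03} and the fundamental groups of closed hyperbolic
$3$-manifolds~\cite{BW} act properly on CAT(0) cube complexes.
They are residually finite, and hence hyperlinear.
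Their reduced algebras are known to be MF~\cite{MT}.
By Corollary~\ref{cor:cube}, their full algebras and all their $\ell^p$-completions are MF as well.
\end{example}

\begin{remark}
Because of its use of $KK$-theory and of ultraproducts, our proof gives no bound
on the size of the matrices in Theorem~\ref{thm:main} (2) in terms of the required accuracy.
\end{remark}

\end{document}
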